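\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Unlikely intersections for two-generator groups]{Unlikely intersections for families of two-generator groups and an Andr\'e--Oort theorem for the Riley slice}
\author{Claude}
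\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an algebraic one-parameter family of representations of the free group of rank two into $\mathrm{SL}_2$, with constant commutator trace. A parameter is special if some primitive element becomes quasi-unipotent there. We give a necessary and sufficient condition for two such families, defined over $\Qb$, to share infinitely many special parameters. For irreducible families, we also determine all subvarieties of a product of parameter curves in which the special points are Zariski dense. This yields an Andr\'e--Oort theorem, in every dimension, for groups generated by two parabolics; here the special points include the cusp groups, the hyperbolic two-bridge link groups and the Heckoid groups. The main step is a rigidity theorem: if the primitive elements converge to an irrational lamination, then the two families differ only by a mapping class and a choice of signs.
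\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notation}
Let $F_2$ be the free group of rank two. Each primitive vector $m\in\Z^2$ is the abelianization of a unique conjugacy class $W_m$ of primitive elements of $F_2$. These classes are the non-peripheral simple closed curves on the once-punctured torus. We put $W_{jm}=W_m^j$. The \emph{slope} of $(q,p)$ is $p/q$, and $\cone(m,n)$ is the open cone spanned by $m$ and $n$.

For a representation $\rho\colon F_2\to\mathrm{SL}_2$, the function $\varphi(m)=\tr\rho(W_m)$ satisfies $\varphi(jm)=T_j(\varphi(m))$, where $T_j(X+X^{-1})=X^j+X^{-j}$. For each basis $(m,n)$ of $\Z^2$, it also satisfies
\begin{equation}\label{eq:markoff}
\begin{split}
\varphi(m+n)+\varphi(m-n)&=\varphi(m)\varphi(n),\\
\varphi(m+n)\,\varphi(m-n)&=\varphi(m)^2+\varphi(n)^2-\kappa,
\end{split}
\end{equation}
where $\kappa-2$ is the trace of the commutator. A function with these properties is a \emph{Markoff map} with invariant $\kappa$ (see \cite{Bow,TWZ}). It is determined by its values at $m,n,m+n$, which may be any solution of $x^2+y^2+z^2-xyz=\kappa$. The reducible representations are those with $\kappa=4$.

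A \emph{family} on a smooth projective curve $C$ over an algebraically closed field $k$ is a Markoff map $\varphi$ with values in $k(C)$ and with $\kappa\in k$. We write $C^\circ$ for the complement of its finitely many poles. An \emph{arc} is either $\PP^1(\R)$ or a closed interval in it with distinct rational endpoints. The triple $(C,\varphi,I)$ is \emph{admissible} if $I$ is an arc and $\varphi(m)$ is nonconstant for each $m\ne0$ with slope in $I$. A point $t\in C^\circ$ is then \emph{special} if
\[
\varphi(r)(t)=\zeta+\zeta^{-1}
\]
for a root of unity $\zeta$ and a primitive vector $r$ with slope in $I$. We say that $r$ is a \emph{witness} for $t$. Finally, $h$ is the absolute logarithmic Weil height.

\subsection{Special points in spaces of Kleinian groups}
Baker and DeMarco \cite{BD} proved that two complex numbers are simultaneously preperiodic under $z^d+c$ for infinitely many $c$ only if they have the same $d$-th power. Ghioca, Krieger, Nguyen and Ye \cite{GKNY} found all plane curves containing infinitely many pairs of postcritically finite parameters of this family, which is a dynamical form of Andr\'e's theorem on singular moduli. See \cite{FG} for general families of polynomials.

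The same questions arise on the other side of Sullivan's dictionary. There the counterpart of the quadratic family is the family of groups
\[
\Gamma_z=\left\langle\begin{pmatrix}1&1\\0&1\end{pmatrix},\begin{pmatrix}1&0\\z&1\end{pmatrix}\right\rangle\qquad(z\in\C),
\]
whose parameter plane contains the Riley slice \cite{KS}. Each rational slope $r\in[0,1]$ gives a simple closed curve on the four-punctured sphere, and its trace in $\Gamma_z$ is the \emph{Farey polynomial} $\Phi_r(z)$ (see \cite{KS,EMS}). Call $z$ special if some $\Phi_r(z)$ has the form $\zeta+\zeta^{-1}$ with $\zeta$ a root of unity. The parameters of the cusp groups, of the hyperbolic two-bridge link groups and of the Heckoid groups are all special. The Andr\'e--Oort problem asks which subvarieties of $\C^N$ contain a Zariski dense set of points with special coordinates. To our knowledge, it has not been treated before, even for plane curves.

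If the slopes are fixed, the problem is the Manin--Mumford problem for a torus. The difficulty is that the slopes vary, and the eigenvalues of different primitive elements satisfy no group law.

\subsection{Our main results}
We begin with two families on the same curve.

\begin{theorem}\label{thm:curve}
Let $(C,\varphi,I)$ and $(C,\varphi',I')$ be admissible and defined over $\Qb$. There are infinitely many points which are special for both families if and only if
\[
\varphi(m)=\varphi'(m')\quad\text{identically on }C
\]
for some nonzero $m,m'\in\Z^2$ with slopes in $I$ and $I'$, respectively.
\end{theorem}

Much more is true when the witnesses have an irrational limit.

\begin{theorem}\label{thm:rigid}
In Theorem~\ref{thm:curve}, assume that $\varphi$ has invariant $\kappa\ne4$. Suppose there is a sequence of distinct common special points whose witnesses for $\varphi$ have slopes converging to an irrational number. Then $\varphi'\circ\sigma=\chi\varphi$ for some $\sigma\in\mathrm{GL}_2(\Z)$ and some character $\chi\colon\Z^2\to\{\pm1\}$.
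\end{theorem}

Let $\pi\colon\Gm^N\to\mathbb A^N$ be given by $X\mapsto X+X^{-1}$ in each coordinate.

\begin{theorem}\label{thm:AO}
For $1\le i\le N$, let $(C_i,\varphi_i,I_i)$ be admissible over $\Qb$, with invariant $\kappa_i\ne4$. Let $V\subseteq\prod_iC_i^\circ$ be an irreducible subvariety. The points with special coordinates are Zariski dense in $V$ if and only if $V$ is an irreducible component of
\begin{equation}\label{eq:special}
\left\{t:\big(\varphi_1(s_1)(t_1),\dots,\varphi_N(s_N)(t_N)\big)\in\pi(G)\right\}
\end{equation}
for some primitive vectors $s_i$ with slopes in $I_i$ and some torsion coset $G\subseteq\Gm^N$.
\end{theorem}

\begin{corollary}\label{cor:riley}
An irreducible subvariety of $\C^N$ contains a Zariski dense set of $N$-tuples of special parameters for $\Gamma_z$ if and only if it is an irreducible component of
\[
\left\{z:\big(\Phi_{r_1}(z_1),\dots,\Phi_{r_N}(z_N)\big)\in\pi(G)\right\}
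\]
for some rational $r_1,\dots,r_N\in[0,1]$ and some torsion coset $G$.
\end{corollary}

For example, the hyperbola $z_1z_2=1$ has only finitely many special points, since two nonconstant coordinates on a curve as in Corollary~\ref{cor:riley} have the same poles. Our theorems also apply to the Maskit slice, which is the family $\varphi(0,1)=2$, $\varphi(1,0)=t$, $\varphi(1,1)=t+2\sqrt{-1}$ with $I=[0,1]$.

\subsection{Connections with earlier work}
For diagonal representations, Theorem~\ref{thm:curve} concerns the points of a curve in $\Gm^4$ which satisfy two multiplicative relations. That is the setting of Bombieri--Masser--Zannier \cite{BMZ} and Maurin \cite{Mau}, so our theorem is a noncommutative counterpart of a case of their results. Ostafe \cite{Ost} studied a different matrix analogue, for two fixed matrix polynomials.

Deroin and Dujardin \cite{DD} proved the equidistribution of all the parameters at which a random word has a given trace. Cantat \cite{Can} developed the complex dynamics of a single pseudo-Anosov class on Markoff surfaces, and Abboud \cite{Abb} studied the common periodic points of two such classes. In our problem the limiting slope is arbitrary, so in general no mapping class preserves the situation.

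We use several ideas from other authors. Comparing potentials by means of small points is the method of \cite{BD}. Passing to a real limit of integer directions and applying the Hodge index theorem is done by DeMarco and Mavraki \cite{DM} for elliptic surfaces. Turning a relation between B\"ottcher coordinates into an algebraic relation goes back to Xie's criterion \cite{Xie}, as used in \cite{FG} and by Gauthier and Zhang \cite{GZ} for H\'enon maps. In place of that criterion we use a dimension count with a sharp leading term.

\subsection{Plan of the paper}
In Section~\ref{sec:strategy} we reduce all our results to Theorem~\ref{thm:key}. Section~\ref{sec:prelim} describes a Markoff map near a pole, and Section~\ref{sec:heights} bounds the heights of special points. In Section~\ref{sec:potentials} we obtain an identity of Laurent series at the poles. We finish the proof in Section~\ref{sec:proof}.

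\section{Strategy for our proofs and a further question}\label{sec:strategy}

\subsection{The key statement}\label{ss:setting}
Let $N\ge2$ and let $(C_i,\varphi_i,I_i)$ be admissible over $\Qb$ for $1\le i\le N$. Let $V\subset\prod_iC_i$ be an irreducible hypersurface which dominates each product of $N-1$ factors. Let $t^{(l)}$ be a \emph{generic} sequence in $V$, meaning that each proper subvariety contains only finitely many of its terms. Assume that each coordinate $t_i^{(l)}$ is special, with witness $r_i^{(l)}$. After passing to a subsequence, $r_i^{(l)}/|r_i^{(l)}|$ converges to some $\theta_i\in\R^2$. We call the index $i$ \emph{toric} if $\theta_i$ has rational slope or if $\kappa_i=4$.

\begin{theorem}\label{thm:key}
With the above notation, the following hold.
\begin{itemize}
\item[(a)] If the index $1$ is not toric, then $N=2$ and $\varphi_2\circ\sigma=\chi\varphi_1$ on $V$. Here $\chi\colon\Z^2\to\{\pm1\}$ is a character, and $\sigma\in\mathrm{GL}_2(\Z)$ maps the ray of $\theta_1$ to the ray of $\theta_2$.
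\item[(b)] If $N=2$ and both indices are toric, then $\varphi_1(m)=\varphi_2(m')$ on $V$ for some nonzero $m,m'$ with slopes in $I_1,I_2$.
\end{itemize}
\end{theorem}

To prove this, we show that the traces of vectors approximating $\theta_i$ have small height, relative to their degree, at the points $t^{(l)}$. The Hodge index theorem then identifies two limiting potentials. Doing this for every complex embedding produces a \emph{rational} matrix $\sigma$ which matches the expansions of the two families at their poles. A dimension count turns this formal matching into algebraic relations, and those relations force $\sigma$ to be integral.

\subsection{Deduction of the main results}
An irrational point of an arc is an interior point; we use this repeatedly.

\begin{proof}[Proof of Theorems~\ref{thm:curve} and~\ref{thm:rigid}]
Apply Theorem~\ref{thm:key} to the diagonal of $C\times C$. Part~(a) gives Theorem~\ref{thm:rigid}. It also gives $\varphi(2m)=\varphi'(2\sigma m)$ for all $m$, and we may take the slope of $m$ close to that of $\theta_1$. By symmetry and part~(b), the direct implication in Theorem~\ref{thm:curve} follows. Conversely, the nonconstant function $\varphi(m)=\varphi'(m')$ takes a value $\zeta+\zeta^{-1}$ at infinitely many points. Apart from the poles of the families, these points are special for both.
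\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AO}]
The map $(\varphi_i(s_i))_i\colon\prod_iC_i\to(\PP^1)^N$ is finite and flat. Hence each component of \eqref{eq:special} dominates $\pi(G)$, and so its special points are dense.

Conversely, choose a generic sequence of special points in $V$ with limiting directions $\theta_i$. For a coordinate which is constant on $V$, use a constant witness. If $\theta_i$ has rational slope, let $s_i$ be the primitive vector on its ray.

Call $J\subseteq\{1,\dots,N\}$ a \emph{circuit} if the coordinates $t_i$ with $i\in J$ form a minimal algebraically dependent set on $V$. If $|J|\ge2$, the closure of the projection of $V$ to these coordinates is as in Subsection~\ref{ss:setting}. By Theorem~\ref{thm:key}(a), a circuit containing an index $i$ with $\theta_i$ irrational is a pair $\{i,j\}$, where $\theta_j$ is irrational and $\varphi_j\circ\sigma=\chi\varphi_i$. These pairs define an equivalence relation on the irrational indices. In each class, pick one index $i$ and a primitive $s_i$ with slope close to that of $\theta_i$, and put $s_j=\sigma s_i$ for the other members.

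On a finite cover of $V$, write $\varphi_i(s_i)=\lambda_i+\lambda_i^{-1}$. We claim that, for each circuit $J$, the functions $\lambda_i$ with $i\in J$ are multiplicatively dependent. This is clear for singletons and for irrational pairs. For any other circuit, the heights of these $\lambda_i$ tend to $0$ along our sequence, by Proposition~\ref{prop:height} below. The claim then follows from Zhang's theorem \cite{Zh2}: an irreducible subvariety of a torus with a generic sequence of height tending to $0$ is a torsion coset. Therefore $\lambda_1,\dots,\lambda_N$ generate a group of rank $\dim V$, and they map into a torsion coset $G$ of dimension $\dim V$. So $V$ is a component of \eqref{eq:special}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:riley}]
Take the family $\varphi(0,1)=0$, $\varphi(1,0)=t$, $\varphi(1,1)=t\sqrt{-1}$, which has $\kappa=0$. It is admissible for $I=[0,1]$, since $\deg\varphi(q,p)=|q|$ by Lemma~\ref{lem:w} below. Up to the usual sign conventions, $\Phi_{p/q}(t^2)=2-\varphi(q,p)^2$ (see \cite[Section~5.3]{ASWY}). A variety with dense special points is defined over $\Qb$. Now apply Theorem~\ref{thm:AO} to a component of its preimage under $z_i=t_i^2$, and note that $\lambda\mapsto-\lambda^2$ takes torsion cosets to torsion cosets. The converse is proved as before.
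\end{proof}

\subsection{A further question}
We may take $\varphi=\varphi'$ in Theorem~\ref{thm:curve}. If $I$ and $I'$ are disjoint, the theorem then concerns representations with two quasi-unipotent simple closed curves, such as doubly cusped punctured torus groups. If the arcs overlap, the conclusion is trivial. Our method does not answer the following question, nor do we treat nonconstant $\kappa$.

\begin{question}
Which families have infinitely many points with two witnesses of different slopes?
\end{question}

\section{Preliminary results}\label{sec:prelim}

In this section, $k$ is algebraically closed of characteristic $0$. We fix a Markoff map $\varphi$ with values in $k((\tau))$, not all in $k[[\tau]]$, and with invariant $\kappa\in k$. Recall that any two triples $\{\pm m,\pm n,\pm(m+n)\}$ attached to bases are joined by a chain of moves which exchange $m+n$ and $m-n$.

\subsection{Poles and eigenvalues}

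\begin{lemma}\label{lem:w}
There is a nonzero linear form $w\colon\Z^2\to\Z$ such that $\varphi(v)$ has pole order $|w(v)|$ for all $v$. (A regular element has pole order $0$.)
\end{lemma}

\begin{proof}
Suppose $\varphi(m)$ and $\varphi(n)$ have pole orders $p\ge q$. By \eqref{eq:markoff}, the elements $\varphi(m\pm n)$ are the roots of a quadratic whose Newton polygon gives the pole orders $p+q$ and $p-q$. The absolute value of a linear form obeys the same rule. So we may choose $w$ to fit one triple and proceed by induction.
\end{proof}

If $w(v)>0$, let $\lambda(v)\in k((\tau))$ be the solution of $\lambda+\lambda^{-1}=\varphi(v)$ with a pole of order $w(v)$. Call a basis $(m,n)$ \emph{positive} if $w(m),w(n)>0$. For such a basis, put $a=\lambda(m)$ and $b=\lambda(n)$. The quadratic with roots $\varphi(m\pm n)$ is
\begin{equation}\label{eq:quadratic}
\big(Y-ab-(ab)^{-1}\big)\big(Y-a/b-b/a\big)=\kappa-4.
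\end{equation}
Write $\lambda(m+n)=abE$, $U_1=a^{-2}$ and $U_2=b^{-2}$. Then $E$ is a unit, and
\[
(E-1)(1-U_1U_2/E)(E+U_1U_2/E-U_1-U_2)=(\kappa-4)U_1U_2.
\]
By Hensel's lemma, $E$ is a power series in $U_1,U_2$ which depends only on $\kappa$, and
\begin{equation}\label{eq:E}
\frac{\lambda(m+n)}{\lambda(m)\lambda(n)}=E=1+(\kappa-4)U_1U_2\,(1+\text{higher terms}).
\end{equation}

\subsection{The character attached to an irrational direction}\label{ss:Z}
Let $\theta\in\R^2$ have irrational slope, and choose the sign of $w$ so that $w(\theta)>0$. A \emph{path to $\theta$} is a sequence of bases $(m_j,n_j)$ with $\theta\in\cone(m_j,n_j)$, in which each basis comes from the previous one by replacing one vector with the sum of both. By the theory of continued fractions, both vectors tend to infinity in the direction of $\theta$, and any two paths to $\theta$ eventually run through the same bases.

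For large $j$, let $Z_j\colon\Z^2\to k((\tau))^\times$ be the homomorphism which agrees with $\lambda$ at $m_j$ and $n_j$. Each ratio $Z_{j+1}(v)/Z_j(v)$ is a power of the unit \eqref{eq:E} for the $j$-th basis. So $Z=\lim Z_j$ exists $\tau$-adically. For each positive basis with $\theta\in\cone(m,n)$, we get
\begin{equation}\label{eq:Z}
\lambda(m)/Z(m)\equiv\lambda(n)/Z(n)\equiv1\pmod{\tau^{2w(m+n)}}.
\end{equation}
If $\kappa=4$, then $E=1$, and so $\varphi(v)=Z(v)+Z(v)^{-1}$ for all $v$.

\begin{lemma}\label{lem:rank}
If $Z(v)$ and $\varphi(v)$ both lie in $k$ for some $v\ne0$, then $\kappa=4$.
\end{lemma}

\begin{proof}
We may take $v$ primitive. Since $w(v)=0$, there is a positive basis $(m,n)$ with $m-n=v$ and $\theta\in\cone(m,n)$. By \eqref{eq:quadratic},
\[
\varphi(v)=a/b+b/a-(\kappa-4)(ab)^{-1}(1+O(\tau)).
\]
By \eqref{eq:Z}, we have $a/b=Z(v)+O((ab)^{-2})$. Hence $\kappa=4$.
\end{proof}

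\subsection{Formal Markoff maps}
We use formal monomials $X^v$ with $X^uX^v=X^{u+v}$. A \emph{formal Markoff map} based at $(m,n)$ is a Markoff map $\vartheta$, with invariant in $k$, such that $X^{-v}\vartheta(v)$ is a power series in $X^{-2m},X^{-2n}$ with constant term $1$ for $v=m,n,m+n$.

\begin{lemma}\label{lem:chart}
Let $(m,n)$ be a positive basis with $\theta\in\cone(m,n)$. There is a formal Markoff map $\vartheta$ based at $(m,n)$, depending only on $\kappa,\theta,m,n$, which the substitution $X^v\mapsto Z(v)$ takes to $\varphi$.
\end{lemma}

\begin{proof}
Iterating \eqref{eq:E} along the path gives $Z(m)=aF_1(a^{-2},b^{-2})$ and $Z(n)=bF_2(a^{-2},b^{-2})$. Here $F_1,F_2$ are power series with constant term $1$ which depend only on $\kappa,\theta,m,n$. Invert this change of variables, and substitute the result in $a+a^{-1}$, $b+b^{-1}$ and $abE+(abE)^{-1}$.
\end{proof}

For a real linear form $\ell$, the \emph{$\ell$-degree} of a series is the largest value of $\ell$ on its exponents. The \emph{top part} is the sum of the terms at which this value is attained.

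\begin{lemma}\label{lem:top}
Let $\vartheta$ be a formal Markoff map based at $(m,n)$, and let $\ell(m),\ell(n)>0$. Then $\vartheta(v)$ has $\ell$-degree $|\ell(v)|$. Its top part is $X^v$ if $\ell(v)>0$, and $X^v+X^{-v}$ if $\ell(v)=0$.
\end{lemma}

\begin{proof}
It suffices to treat primitive $v$. First let $\ell$ be injective on $\Z^2$. The claim holds for $m,n,m+n$. If it holds for a basis $(u,v)$ with $\ell(u)>\ell(v)>0$, then $\vartheta(u+v)\vartheta(u-v)$ has top part $X^{2u}$ by \eqref{eq:markoff}. So the claim for one of $u\pm v$ implies it for the other, and induction applies.

For a general $\ell$, perturb it in both directions to find the two extreme terms of the top part. When $\ell(v)=0$, there is no constant term, because all exponents of $\vartheta(v)$ lie in $v+2\Z^2$ by induction on \eqref{eq:markoff}.
\end{proof}

\subsection{Recovering the lattice from the eigenvalues}
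Put $L(v)=\dlog\lambda(v)$ for $w(v)>0$. The next lemma is a formal version of the corners of the stable norm found by McShane and Rivin \cite{MR}.

\begin{lemma}\label{lem:corner}
Let $u^-,u^+$ be independent lattice vectors in the cone of a positive basis, and let $u$ be the primitive vector on the ray of $u^-+u^+$. Assume that $w(v)>w(u)$ for each primitive $v\ne u$ in the closed cone spanned by $u^-,u^+$. Then
\[
L(u^-+u^+)-L(u^-)-L(u^+)
\]
is zero if $\kappa=4$, and vanishes to order exactly $2w(u)-1$ otherwise.
\end{lemma}

\begin{proof}
Each primitive $v$ in the cone of the positive basis is the sum of a unique basis $(m_v,n_v)$ obtained from it by repeated subdivision. Let $E_v$ be the corresponding unit \eqref{eq:E}. Define $c_v(xm_v+yn_v)=\min(x,y)$ for $x,y\ge0$, and $c_v=0$ elsewhere. By induction on the number of subdivisions,
\[
L=(\text{a linear function})+\sum_vc_v\,\dlog E_v
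\]
on this cone, and the sum is finite at each lattice point. The form $\dlog E_v$ is zero if $\kappa=4$, and has order $2w(v)-1$ otherwise.

The function $c_v$ is linear on the closed cone of $u^-,u^+$ unless that cone contains one of $m_v,n_v,v$. For $v\ne u$, this forces $w(v)>w(u)$. The cone contains neither $m_u$ nor $n_u$, so $c_u(u^-+u^+)\ne c_u(u^-)+c_u(u^+)$. The lemma follows.
\end{proof}

\section{Heights}\label{sec:heights}

\subsection{A local estimate}
Let $\psi$ be a Markoff map over a field with an absolute value. Put $c=2$ in the archimedean case and $c=1$ otherwise. A basis $(m,n)$ is \emph{escaping} if
\[
|\psi(m)|>c,\qquad|\psi(n)|>c,\qquad|\psi(m+n)|\ge|\psi(m-n)|.
\]
The following argument is due to Bowditch \cite{Bow}.

\begin{lemma}\label{lem:escape}
If $(m,n)$ is escaping, then $|\psi(r)|>c$ for each primitive $r\in\cone(m,n)$.
\end{lemma}

\begin{proof}
By \eqref{eq:markoff}, we have $|\psi(m+n)|\ge|\psi(m)\psi(n)|/c>\max(|\psi(m)|,|\psi(n)|)$. Then $\psi(2m+n)=\psi(m)\psi(m+n)-\psi(n)$ gives $|\psi(2m+n)|>|\psi(n)|$. So $(m,m+n)$ is escaping, as is $(m+n,n)$. We conclude by induction.
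\end{proof}

In particular, if $r$ is a witness for $t$, then at no place is a basis whose cone contains $r$ escaping for the specialization of $\varphi$ at $t$.

\subsection{Small heights in the limiting direction}\label{ss:M}
To a nonzero $\theta\in\R^2$ we attach a group $M$ and vectors $u_j\in M$, as follows.
\begin{itemize}
\item If $\theta$ has irrational slope, then $M=\Z^2$ and $u_j=m_j+n_j$ for a path to $\theta$.
\item If $\theta$ lies on the ray of a primitive vector $s$, then $M=\Z s$ and $u_j=js$.
\end{itemize}
In both cases, $M\otimes\R$ is the smallest rational subspace containing $\theta$. In the next proof we first bound the height of the parameter by comparing degrees, and then deduce smallness; the same two steps appear in \cite[Proposition~5.3]{AG}.

\begin{proposition}\label{prop:height}
Let $(C,\varphi,I)$ be admissible over $\Qb$. Let $t_l$ be a generic sequence of special points, with witnesses $r_l$ such that $r_l/|r_l|\to\theta$. Then the $t_l$ have bounded height, and
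\begin{equation}\label{eq:small}
\limsup_{l\to\infty}h\big(\varphi(u_j)(t_l)\big)=o(|u_j|)\qquad(j\to\infty).
\end{equation}
In the rational case, writing $\varphi(s)=\lambda+\lambda^{-1}$, we have $h(\lambda(t_l))\to0$.
\end{proposition}

\begin{proof}
First let $\theta$ be irrational. A basis which is not escaping satisfies
\[
|\psi(m+n)|\le c'\max\big(|\psi(m)|,|\psi(n)|,|\psi(m-n)|\big),
\]
where $c'=3$ at archimedean places and $c'=1$ elsewhere. For fixed $j$ and large $l$, the vector $r_l$ lies in the first $j+1$ cones of the path. Let $h_C\ge1$ be a height of degree one on $C$. Summing over all places gives
\begin{equation}\label{eq:linear}
h\big(\varphi(u_j)(t_l)\big)\le c_0h_C(t_l)+(j+1)\log3,
\end{equation}
with $c_0$ independent of $j$ and $l$.

By Lemma~\ref{lem:w}, the degree of $\varphi(u_j)$ tends to infinity. Using \eqref{eq:linear} for one $j$ with $\deg\varphi(u_j)>c_0$, we see that $h_C(t_l)$ is bounded. So the left side of \eqref{eq:small} is $O(j)$. Finally, $|u_j|/j\to\infty$, because $u_{j+1}-u_j\in\{m_j,n_j\}$.

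Now let $\theta$ be rational. The function $x=\varphi(s)$ is nonconstant, as $I$ is closed. If $r_l=s$, then $h(\lambda(t_l))=0$. For the other $l$, treat each side of $s$ separately. We then have a basis $(m,s)$ and integers $J=J_l\to\infty$ such that $r_l$ equals $m+Js$ or lies in $\cone(m+Js,m+(J+1)s)$.

Put $y_j=\varphi(m+js)$. On a cover of $C$, the recurrence \eqref{eq:markoff} gives $y_j=\alpha_1\lambda^j+\alpha_2\lambda^{-j}$. For large $j$, the slope of $m+js$ lies in $I$, so $y_j\ne0$. After inverting $\lambda$ if necessary, we thus have $\alpha_1\ne0$.

At $t_l$, Lemma~\ref{lem:escape} shows that at each place either $\min(|y_J|,|y_{J+1}|)\le c$ or $|y_Jy_{J+1}-x|<|x|$. In both cases, $\min(|y_J|,|y_{J+1}|)\le c\max(1,|x|)$. At places where $|\lambda|>1$, it follows that $|\alpha_1||\lambda|^J\le c'\max(1,|\alpha_2|)\max(1,|x|)$. Hence, at $t_l$,
\[
J\,h(\lambda)\le h(\alpha_1)+h(\alpha_2)+h(x)+\log3=O(h(\lambda)+1),
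\]
since $\lambda$ is nonconstant. So $h(\lambda(t_l))\to0$, and the other assertions follow.
\end{proof}

\section{An identity at the poles}\label{sec:potentials}

\subsection{Statement}
We return to the setting of Subsection~\ref{ss:setting}. Let $k$ be an algebraic closure of the function field of $C_3\times\dots\times C_N$; thus $k=\Qb$ if $N=2$. Let $C/k$ be the normalization of a component of the geometric generic fibre of $V$ over this product. Then $\varphi_1$ and $\varphi_2$ pull back to families $\varphi$ and $\varphi'$ on $C$. A prime will always refer to the second family.

Each pole $e$ of $\varphi$ has a linear form $w_e$, and $d(v)=\sum_e|w_e(v)|$ is the degree of $\varphi(v)$. Let $\theta$ be the positive multiple of $\theta_1$ with $d(\theta)=1$. Let $S$ be the set of poles with $w_e(\theta)\ne0$, and choose signs so that $w_e(\theta)>0$ for $e\in S$. The real divisor $D=\sum_{e\in S}w_e(\theta)\,e$ has degree $1$.

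For $e\in S$, we have a homomorphism $Z_e\colon M\to k((\tau_e))^\times$. It is given by Subsection~\ref{ss:Z} in the irrational case, and by $Z_e(s)=\lambda(s)$ in the rational case. Put $\omega_e(v)=\dlog Z_e(v)$, which is linear in $v$. By \eqref{eq:Z} and the formula $\varphi=\lambda(1+\lambda^{-2})$, for large $j$,
\begin{equation}\label{eq:order}
\dlog\varphi(u_j)-\omega_e(u_j)\ \text{ vanishes at $e$ to order exactly }2w_e(u_j)-1.
\end{equation}

\begin{proposition}\label{prop:W}
We have $S=S'$, and $(\theta,\theta')$ lies in the real span of
\[
\mathcal W=\{(v,v')\in M\oplus M':\omega_e(v)=\omega'_e(v')\text{ for all }e\in S\}.
\]
\end{proposition}

For the proof, we spread $C$ out to a smooth family of connected projective curves $\mathcal C\to B$ over $\Qb$, where $B$ is irreducible, affine and \'etale over $C_3\times\dots\times C_N$. After shrinking $B$, the poles are disjoint sections along which the pole orders are constant, and all coefficients of $\omega_e(v)$ and $\omega_e'(v')$ are regular on $B$. If $N=2$, then $B$ is a point.

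\subsection{Limiting potentials}
Fix an embedding $\iota\colon\Qb\to\C$, and normalize $dd^c\log|\tau|=\delta_0$. Put
\[
g_j=\frac{\log^+|\varphi(u_j)|}{d(u_j)}.
\]
These functions come from $C_1(\C)$. By induction on \eqref{eq:markoff}, they are bounded above by a fixed multiple of $1+\log^+\max(|x|,|y|,|z|)$, where $(x,y,z)$ is one triple of traces. They are nonnegative, and subharmonic away from the poles. So a subsequence converges in $L^1$ to some $g\ge0$. On each complex fibre $\mathcal C_p$, we have $dd^cg=\mu-D$ for a probability measure $\mu$.

Let $e\in S$. On a fixed punctured disc about $e$, we have $|\varphi(u_j)|>2$ for all large $j$. This is clear in the rational case, and otherwise follows from Lemma~\ref{lem:escape}, since a positive basis is escaping near $e$. So $g$ is harmonic on this punctured disc, the measure $\mu$ vanishes near $e$, and \eqref{eq:order} gives
\begin{equation}\label{eq:dg}
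2\partial g=\omega_e(\theta)\quad\text{as Laurent series at }e.
\end{equation}

We define $g'$ and $\mu'$ in the same way, along a common subsequence. We also get measures $\mu_{i,j}\to\mu_i$ on $C_i(\C)$ for $i\ge3$. The $\mu_i$ have no atoms, since their potentials are nonnegative. Let $\beta_j\to\beta$ be the pullbacks to $B(\C)$ of the products of these measures. The support of $\beta$ is Zariski dense.

We need two facts about adelic $\Q$-line bundles on a normal projective variety of dimension $N-1$ over a number field. We apply them to pullbacks of $\mathcal O(1)$ with the Weil metric. These bundles are nef, so all their intersection numbers are nonnegative.
\begin{itemize}
\item (Zhang \cite{Zh1}.) Let $\overline A$ be the pullback, under a generically finite morphism, of a nef adelic bundle with ample underlying bundle. Then $\overline A^N\le N\cdot A^{N-1}\cdot\liminf h_{\overline A}$ along any generic sequence.
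\item (Yuan--Zhang \cite{YZ}.) Let $\overline P_3,\dots,\overline P_N$ be nef, with big underlying bundles. If $\overline A$ is integrable and $A\cdot P_3\cdots P_N=0$, then $\overline A^2\cdot\overline P_3\cdots\overline P_N\le0$.
\end{itemize}
In the second fact, bigness may be replaced by the condition that $P_3\cdots P_N$ has positive degree. To see this, perturb all the bundles by small multiples of an ample one and pass to the limit.

\begin{lemma}\label{lem:measures}
Let $p$ be in the support of $\beta$. On $\mathcal C_p$, we have $\mu'=\mu$. Moreover, for each rational $c>0$,
\[
dd^c\max(g,cg')=\delta_c\,\mu-\max(D,cD'),\qquad\text{where }\delta_c=\deg\max(D,cD').
\]
\end{lemma}

\begin{proof}
Each of $g_j$, $g_j'$ and $\max(g_j,cg_j')$ is the Green function of a rational multiple of a pullback of the Weil metric. For the third one, use the map to $\PP^2$ given by $1$ and suitable powers of $\varphi(u_j)$ and $\varphi'(u_j')$. Rescale these three bundles to have degree $1$ on the fibres, and let $\overline A_j,\overline A_j^{*}$ be any two of them. For $i\ge3$, let $\overline P_{i,j}$ be the analogous bundle with curvature $\mu_{i,j}$. We work on a projective model of $\mathcal C$ on which all these maps are defined, over a totally imaginary number field.

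The geometric intersection numbers of these bundles are bounded in $j$. By \eqref{eq:small}, their limiting heights along a lift of $t^{(l)}$ tend to $0$ as $j\to\infty$. Zhang's inequality for their sum shows that all their arithmetic intersection numbers tend to $0$. In particular,
\[
(\overline A_j-\overline A_j^{*})^2\cdot\overline P_{3,j}\cdots\overline P_{N,j}\to0.
\]
Let $f$ be a smooth function with compact support on $\mathcal C(\C)$, viewed as a metric on the trivial bundle. The Hodge index theorem and the Cauchy--Schwarz inequality give
\[
\int_{B(\C)}\left(\int_{\mathcal C_p}f\,\big(c_1(\overline A_j)-c_1(\overline A_j^{*})\big)\right)d\beta_j(p)\to0,
\]
because $\int df\wedge d^cf\wedge\beta_j$ is bounded.

The potentials converge in $L^1(\mathcal C_p)$, locally uniformly in $p$. Away from the ramification of $\mathcal C_p$ over $C_1$ and $C_2$ this is clear, and near the ramification it follows from the uniform upper bound. So the inner integrals, which are continuous in $p$, converge locally uniformly. Since we may multiply $f$ by any smooth function of $p$, their limit vanishes on the support of $\beta$. This proves the lemma.
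\end{proof}

Let $S^+$ be the set where $D>D'$, and $S^-$ the set where $D<D'$. A \emph{logarithmic form} will mean a $1$-form whose poles are simple and lie in $S\cup S'$.

\begin{lemma}\label{lem:alternative}
Let $p$ be in the support of $\beta$. The following hold on $\mathcal C_p$.
\begin{itemize}
\item[(a)] If $D=D'$, then $\omega_e(\theta)=\omega_e'(\theta')$ for all $e\in S$.
\item[(b)] If $D\ne D'$, then $S\cup S'=S^+\cup S^-$. The series $\omega_e(\theta)$ for $e\in S^+$ are the expansions of a single logarithmic form, and so are the series $\omega_e'(\theta')$ for $e\in S^-$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $f=g-g'$ satisfies $dd^cf=D'-D$. In case~(a) it is constant, and \eqref{eq:dg} applies.

In case~(b), work on the complement of $S\cup S'$, where $f$ is harmonic and nonconstant. There $f^+=\max(g,g')-g'$ has Laplacian $(\delta_1-1)\mu$, and $\delta_1>1$. So $\mu$ is supported on $\{f=0\}$, and $g-f^+/(\delta_1-1)$ is harmonic.

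On a component of $\{f>0\}$, the functions $g$, $g'$ and $\max(g,cg')$ are harmonic. So $g-cg'$ does not change sign there, for any rational $c>0$. Thus $g'/g$ is constant on this component, and $g$ is a multiple of $f$ on it. By analytic continuation, $g-f^+/(\delta_1-1)$ is a multiple of $f$ everywhere. Therefore $g$ and $g'$ are linear combinations of $f$ and $f^+$.

In particular, they are bounded near any point at which $D$ and $D'$ agree, so no such point lies in $S\cup S'$. Also, $f>0$ near $S^+$ and $f<0$ near $S^-$. By \eqref{eq:dg}, the required forms are multiples of $\partial f$.
\end{proof}

\subsection{Descent to rational directions}

\begin{lemma}\label{lem:descent}
Let $\xi\in\R^n$ and let $a_1,\dots,a_n$ be regular functions on $B$. Suppose that, for every embedding $\iota$, the function $\sum_i\xi_i\,\iota(a_i)$ vanishes on a Zariski dense set of complex points. Then $\sum_iv_ia_i=0$ for each rational vector $v$ in the smallest rational subspace containing $\xi$.
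\end{lemma}

\begin{proof}
Expanding in a $\Qb$-basis of functions, we may assume that the $a_i$ are algebraic numbers. Write $a_i=\sum_jb_jq_{ij}$, where $q_{ij}\in\Q$ and $(b_j)$ is a basis of a number field. The matrix $(\iota(b_j))$ is invertible, so $\sum_i\xi_iq_{ij}=0$ for each $j$. These rational equations also hold for $v$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:W}]
If $D=D'$, apply Lemma~\ref{lem:descent} to each coefficient of the identities in Lemma~\ref{lem:alternative}(a). It remains to exclude $D\ne D'$.

The expansions at $S^+$ of the logarithmic forms make up a finite-dimensional space. It is cut out by linear equations over $\mathcal O(B)$, each involving finitely many coefficients. Apply Lemmas~\ref{lem:alternative}(b) and~\ref{lem:descent} to these equations. For each $v\in M$, we obtain a logarithmic form $\eta(v)$ on $C$ whose expansion at every $e\in S^+$ is $\omega_e(v)$.

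By \eqref{eq:order}, the form $\dlog\varphi(u_j)-\eta(u_j)$ is nonzero and has at least $\sum_{e\in S^+}(2w_e(u_j)-1)$ zeros. It has at most $d(u_j)+O(1)$ poles. Dividing by $d(u_j)$ and letting $j\to\infty$, we get $\deg D|_{S^+}\le1/2$. Likewise $\deg D'|_{S^-}\le1/2$. As $S^+$ is nonempty,
\[
1=\deg D'|_{S^+}+\deg D'|_{S^-}<\deg D|_{S^+}+\tfrac12\le1,
\]
which is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:key}}\label{sec:proof}

\subsection{The case of two toric indices}
Here $k=\Qb$. Fix $e\in S$. For $v\in M$ we have $\varphi(v)=Z_e(v)+Z_e(v)^{-1}$, and similarly for $\varphi'$. So all $Z_e(v)$ and $Z_e'(v')$ are rational functions on one finite cover of $C$, to which we lift the points $t^{(l)}$. The function
\[
(v,v')\longmapsto h\big((Z_e(v)/Z_e'(v'))(t^{(l)})\big)
\]
extends to a seminorm $\|\cdot\|_l$ on $(M\oplus M')\otimes\R$. These seminorms are uniformly bounded by Proposition~\ref{prop:height}. Approximating $(\theta,\theta')$ by $(u_j/d(u_j),u_j'/d'(u_j'))$ and using \eqref{eq:small}, we get $\|(\theta,\theta')\|_l\to0$.

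For $(v,v')\in\mathcal W$, the ratio $Z_e(v)/Z_e'(v')$ is constant. So the seminorm does not depend on $l$ on $\mathcal W\otimes\R$, and it vanishes at $(\theta,\theta')$. A finitely generated subgroup of $\Qb^\times$ modulo torsion embeds discretely under its logarithmic absolute values. Hence the null space of this seminorm is spanned by the $(v,v')\in\mathcal W$ for which the constant is $1$. Choose such a pair $(m,m')$ with direction close to that of $(\theta,\theta')$. Then $\varphi(m)=\varphi'(m')$, and the slopes lie in $I_1$ and $I_2$. This proves part~(b).

\subsection{Two commensurable lattices}
From now on, $\theta$ has irrational slope and $\kappa\ne4$. Then $S$ consists of all the poles of $\varphi$. If $\omega_e(v)=0$ for all $e$, then all $w_e(v)$ vanish and $\varphi(v)$ is constant, so $v=0$ by Lemma~\ref{lem:rank}. Thus $\mathcal W\otimes\Q$ injects into $M'\otimes\Q$. By Proposition~\ref{prop:W}, it surjects onto $M\otimes\Q=\Q^2$. Therefore $\theta'$ is irrational, and $\mathcal W\otimes\Q$ is the graph of some $\sigma\in\mathrm{GL}_2(\Q)$ with $\sigma\theta=\theta'$.

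We use $\sigma$ to regard $\varphi'$ as a Markoff map on $\Lambda'=\sigma^{-1}\Z^2$. Put $\Lambda=\Z^2$, $\Lambda_0=\Lambda\cap\Lambda'$ and $\Lambda_1=\Lambda+\Lambda'$. Now $\theta'=\theta$, $\omega_e'=\omega_e$ and $w_e'=w_e$. So $\chi_e=Z_e'/Z_e$ is a character $\Lambda_0\to k^\times$. Extend each $\chi_e$ to $\Lambda'$, using equal extensions for equal characters. Then extend $Z_e$ to $\Lambda_1$ by requiring $Z_e'=\chi_eZ_e$ on $\Lambda'$. We let $A$ be the number of distinct characters $\chi_e$.

\begin{lemma}\label{lem:renorm}
There are bases $(m,n)$ of $\Lambda$ and $(m',n')$ of $\Lambda'$, linear maps $\gamma_i$ which are automorphisms of both lattices, and numbers $q_i\to\infty$, with the following properties.
\begin{itemize}
\item[(a)] The bases $\gamma_i(m,n)$ and $\gamma_i(m',n')$ go to infinity along paths to $\theta$.
\item[(b)] There is a linear form $\nu$, positive on $m,n,m',n'$, such that $w_e\circ\gamma_i/q_i\to w_e(\theta)\,\nu$ for all $e\in S$.
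\item[(c)] For each nonzero $v\in\Lambda_1$ and each $e\in S$, we have $|w_e(\gamma_iv)|\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Take linear coordinates $(x,y)$ in which $\theta=(1,0)$. For a basis $(u,v)$ far along a path, $x(u)|y(v)|+x(v)|y(u)|$ is the covolume of the lattice. The path for $\Lambda$ infinitely often discards the vector with the smaller $x$-coordinate. The next basis then has both $x$-coordinates in some interval $[q,2q]$, and its $y$-coordinates are $O(1/q)$.

In the coordinates $(x/q,qy)$, the lattice $\Lambda$ thus has a bounded basis and a fixed covolume. So there is $\epsilon>0$, independent of $q$, such that $\Lambda'$ has no nonzero vector in $[-\epsilon,\epsilon]^2$ in these coordinates. Consider the last basis $(u,v)$ on the path for $\Lambda'$ with, say, $x(u)<\epsilon q$. Then $|y(u)|>\epsilon/q$, so $x(v)=O(q)$. The next basis has both $x$-coordinates between $\epsilon q$ and $O(q)$, and its $y$-coordinates are $O(1/q)$.

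The matrix relating the two chosen bases has bounded entries and bounded denominators. Along a subsequence it is constant, and this defines the $\gamma_i$. Along a further subsequence, $x\circ\gamma_i/q_i$ converges to a form $\nu$ as in~(b). Finally, $y(\gamma_iv)\to0$ for fixed $v$. Since $\theta$ is irrational, this gives $|x(\gamma_iv)|\to\infty$ for $v\ne0$, and (c) follows.
\end{proof}

\subsection{A limiting algebra}
Apply Lemma~\ref{lem:chart} to the bases in Lemma~\ref{lem:renorm}(a), and transport the result by $\gamma_i$. We get formal Markoff maps $\vartheta_i$ and $\vartheta_i'$, based at $(m,n)$ and $(m',n')$. Let $\vartheta'_{i,e}$ be obtained from $\vartheta_i'$ by $X^v\mapsto\chi_e(\gamma_iv)X^v$. The substitution
\begin{equation}\label{eq:subst}
X^v\mapsto Z_e(\gamma_iv)
\end{equation}
takes $\vartheta_i(v)$ and $\vartheta'_{i,e}(v)$ to the expansions of $\varphi(\gamma_iv)$ and $\varphi'(\gamma_iv)$ at $e$.

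Fix a nonprincipal ultrafilter on the indices $i$; ``almost all'' will refer to it. Let $\F$ be the ultrapower of $k$. Taking classes coefficient by coefficient gives formal Markoff maps $\vartheta,\vartheta'$ over $\F$. It also gives characters $\chi_e^*=(\chi_e\circ\gamma_i)_i$ and the corresponding twists $\vartheta_e'$ of $\vartheta'$. Keep one $e$ for each of the $A$ characters; the resulting $\chi_e^*$ are distinct on $\Lambda_0$.

Choose real coordinates $(v_1,v_2)$ such that $\nu=v_1+v_2$ and $m,n,m',n'$ lie in the interior of the quadrant $\Sigma=\{v_1,v_2\ge0\}$. Let $\mathcal S$ be the integral domain of series over $\F$ whose exponents lie in $\Lambda_1$ and have $v_1,v_2$ bounded above. Let $R\subset\mathcal S^A$ be the $\F$-algebra generated by the $\vartheta(v)$, embedded diagonally, and the elements $\Theta(v)=(\vartheta'_e(v))_e$.

Write an element $f\in R$ as a polynomial in these generators, and choose sequences representing its coefficients. Replacing the generators by $\varphi(\gamma_iv)$ and $\varphi'(\gamma_iv)$ gives functions $f_i\in k(C)$, which are regular outside $S$.

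\begin{lemma}\label{lem:vanish}
If $\nu<0$ on all exponents of $f\in R$, then $f_i=0$ for almost all $i$, and $f=0$.
\end{lemma}

\begin{proof}
The expansion of $f_i$ at any $e\in S$ comes from applying \eqref{eq:subst} to a series supported in a fixed translate of $-\Sigma$. The monomial $X^v$ acquires the order of vanishing
\[
-w_e(\gamma_iv)=-q_i\big(w_e(\theta)\nu(v)+o(|v|)\big).
\]
Fix $T\ge1$. For large $i$, all monomials with $\nu(v)<-T$ have order greater than $Tq_iw_e(\theta)/2$. There are only finitely many other monomials, and for almost all $i$ those which occur are exactly those of the corresponding component of $f$. Hence $f_i$ vanishes at every $e\in S$, and so $f_i=0$.

Suppose that some exponent $v$ occurs in a component of $f$, and take $T=4|\nu(v)|+1$. By Lemma~\ref{lem:renorm}(c), the finitely many monomials with $\nu\ge-T$ have distinct orders for large $i$. The least order which occurs is smaller than $Tq_iw_e(\theta)/2$. So $f_i\ne0$ for almost all $i$, a contradiction.
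\end{proof}

Let $R_H$ be the space of elements of $R$ whose exponents satisfy $v_1,v_2\le H$. By Lemma~\ref{lem:vanish}, such an element is determined by its coefficients in the triangle $\{v_1,v_2\le H,\ v_1+v_2\ge0\}$. Therefore
\begin{equation}\label{eq:upper}
\dim_\F R_H\le\frac{2AH^2}{\operatorname{covol}\Lambda_1}+O(H).
\end{equation}

\subsection{Algebraic relations between the two families}

\begin{proposition}\label{prop:relation}
Let $u\in\Lambda_0\setminus\Sigma$ satisfy $\nu(u)>0$. Then, for almost all $i$, the ratio $\lambda'(\gamma_iu)/\lambda(\gamma_iu)$ is constant at each $e\in S$.
\end{proposition}

\begin{proof}
Choose a linear form $\ell$, integral on $\Lambda_1$, which vanishes at $u$ and is positive on $\Sigma\setminus\{0\}$. Put $Q_c(x,y)=x^2+y^2-(c+c^{-1})xy+(c-c^{-1})^2$, so that
\begin{equation}\label{eq:Q}
Q_c(\lambda+\lambda^{-1},y)=\big(y-c\lambda-(c\lambda)^{-1}\big)\big(y-\lambda/c-c/\lambda\big).
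\end{equation}
Consider
\[
\Xi=\prod_eQ_{\chi_e^*(u)}\big(\vartheta(u),\Theta(u)\big)\in R.
\]
By Lemma~\ref{lem:top} and \eqref{eq:Q}, each component of $\Xi$ has $\ell$-degree at most $-1$. We will show that $\Xi=0$. Assume otherwise; we construct too many independent elements for \eqref{eq:upper}.

By the independence of characters, there are $b_1,\dots,b_A\in\Lambda_0$ with $\det(\chi_e^*(b_j))\ne0$. Choose representatives $b$ for $\Lambda'/\Lambda_0\cong\Lambda_1/\Lambda$ such that $\ell(b+b_j)>0$ for all $j$. Our first collection consists of the elements
\[
\vartheta(a)\,\Theta(b+b_j),\qquad a\in\Lambda\cap[-H,H]^2,\quad\ell(a)>0.
\]
They lie in $R_{H+O(1)}$, by Lemma~\ref{lem:top} applied to the forms $v_1$ and $v_2$. Their top parts for $\ell$ are
\[
\big(\chi_e^*(b)\chi_e^*(b_j)\big)_e\,X^{a+b+b_j}.
\]
These top parts are linearly independent, because the exponent determines $b$. So each nontrivial linear combination of the first collection has a component of positive $\ell$-degree. The size of this collection is
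\[
A\,[\Lambda_1:\Lambda]\,\frac{2H^2}{\operatorname{covol}\Lambda}+O(H)=\frac{2AH^2}{\operatorname{covol}\Lambda_1}+O(H).
\]

Next, choose $c_1\ge1$ with $\Xi\in R_{c_1}$, and put $p=\lfloor H/(2c_1)\rfloor$. Our second collection consists of the elements
\[
\Xi^p\,\vartheta(a),\qquad a\in\Lambda\cap[-H/2,H/2]^2,\quad0<\ell(a)<p.
\]
They lie in $R_H$, and they are independent because $\mathcal S$ is a domain. All their components have negative $\ell$-degree, so the union of the two collections is independent. For large $H$, the second collection has at least $c_2H^2$ elements, with $c_2>0$ fixed. This contradicts \eqref{eq:upper}.

So $\Xi=0$. By Lemma~\ref{lem:vanish}, for almost all $i$ there is $c\in k^\times$ with $Q_c(\varphi(\gamma_iu),\varphi'(\gamma_iu))=0$. The proposition now follows from \eqref{eq:Q}.
\end{proof}

\subsection{Conclusion of the proof}
Fix a pole $e$, and choose an irrational direction outside $\Sigma$ on which $\nu>0$. Going far along paths to this direction, we find a basis of $\Lambda$ and a basis of $\Lambda'$ whose closed cones, without the origin, lie in $\{\nu>0\}\setminus\Sigma$. Let $\Omega$ be the intersection of their open cones.

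Take a rational ray in $\Omega$, with primitive vectors $u\in\Lambda$ and $u'\in\Lambda'$. Choose independent $u^-,u^+\in\Lambda_0\cap\Omega$ whose sum lies on this ray. Take their directions so close to the ray that each primitive vector of $\Lambda$ or $\Lambda'$ in their closed cone, off the ray, has $\nu>2\max(\nu(u),\nu(u'))$.

By Lemma~\ref{lem:renorm}(b), Lemma~\ref{lem:corner} applies to $\gamma_iu^-,\gamma_iu^+$ for both families once $i$ is large. By Proposition~\ref{prop:relation}, the two differences in that lemma are equal for almost all $i$. Since $\kappa\ne4$, it follows that $\kappa'\ne4$ and $w_e(\gamma_iu)=w_e(\gamma_iu')$. Thus $u=u'$. The primitive vectors in an open cone generate the lattice, so $\Lambda=\Lambda'$. In other words, $\sigma\in\mathrm{GL}_2(\Z)$.

Finally, take a basis $(a,b)$ inside $\Omega$. Fix a large $i$ for which $\chi(v)=\lambda'(\gamma_iv)/\lambda(\gamma_iv)$ is constant at the five vectors $a$, $b$, $a+b$, $2a+b$ and $3a+2b$. Let $(u,v)$ be any of the bases $(a,b)$, $(a,a+b)$ and $(a+b,2a+b)$. Comparing the first two terms of \eqref{eq:E} for the two families gives
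\[
\chi(u+v)=\chi(u)\chi(v)\quad\text{and}\quad\chi(u+v)^2=\frac{\kappa'-4}{\kappa-4}.
\]
For the third basis, we get $\chi(u)^2=\chi(v)^2=\chi(u)^2\chi(v)^2$. So $\chi(u),\chi(v)\in\{\pm1\}$ and $\kappa'=\kappa$. Hence $\varphi'$ agrees with a twist of $\varphi$ by a sign character at $\gamma_iu$, $\gamma_iv$ and $\gamma_i(u+v)$, and therefore everywhere.

In the original notation, we have proved that $\varphi_2\circ\sigma=\chi\varphi_1$ on $V$ for a sign character $\chi$. This is a nontrivial algebraic relation between $t_1$ and $t_2$. Since any $N-1$ coordinates are independent on $V$, we must have $N=2$. The proof of Theorem~\ref{thm:key} is complete.\qed

\end{document}
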